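\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[subsection]{Remark}
\newtheorem{para}[subsection]{}

\newcommand{\C}{\mathbf{C}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\et}{\text{\rm \'et}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\BS}{\mathrm{BS}}
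\newcommand{\RBS}{\mathrm{RBS}}
\newcommand{\ZR}{\mathrm{ZR}}
\newcommand{\Pl}{\mathrm{Pl}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\bs}{\backslash}

\begin{document}

\title{Spaces of ratios of varieties and arithmetic models of Borel--Serre compactifications}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We define a space of ratios and its \'etale topos for every normal variety of characteristic zero. For a Baily--Borel compactification, we prove that this space maps onto the reductive Borel--Serre compactification with acyclic fibers. It follows that the profinite homotopy types of the reductive Borel--Serre and the Borel--Serre compactifications of any Shimura variety are defined over the reflex field.
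\end{abstract}

\renewcommand{\thefootnote}{\fnsymbol{footnote}}
\footnote[0]{MSC2020: Primary 14G35; Secondary 14F20, 14F35, 14G22}
\footnote[0]{Keywords: ratio space, Shimura variety, reductive Borel--Serre compactification, \'etale homotopy type}

\section*{Contents}

\noindent\S\ref{s:intro}. Introduction

\noindent\S\ref{s:def}. Ratio spaces of varieties, main theorems

\noindent\S\ref{s:topos}. Quotient topoi

\noindent\S\ref{s:gaga}. Proper base change and GAGA

\noindent\S\ref{s:smooth}. Ratios at a smooth point

\noindent\S\ref{s:map}. The map to the reductive Borel--Serre compactification

\noindent\S\ref{s:fib}. Acyclicity of the fibers

\noindent\S\ref{s:gal}. Borel--Serre compactification and Galois actions

\noindent References

\section{Introduction}\label{s:intro}

The Baily--Borel compactification $Y$ of a Shimura variety $X$ is a variety over a number field, and so are the toroidal compactifications. The Borel--Serre compactification $X^{\BS}$ and the reductive Borel--Serre compactification $X^{\RBS}$ are real spaces whose strata can have odd dimension. They have nevertheless long been expected to be arithmetic objects.

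Goresky and Tai \cite{GT} connected $X^{\RBS}$ with the toroidal compactifications, and \cite{KNU2} did so through spaces of ratios. Ayoub and Zucker \cite{AZ} proved that the rational cohomology of $X^{\RBS}$ is the realization of a motive attached to $Y$, and Nair and Vaish \cite{NV} obtained this cohomology by a weight truncation. Both constructions need rational coefficients. Recently the ratio spaces of log schemes were given an \'etale topology \cite{KNU3}. It is used in \cite{FKKN} to make the spectral sequence of the parabolic boundary components of $X^{\BS}$ a spectral sequence of Galois representations.

In this paper, we show that the space $X^{\RBS}$ itself is recovered from the variety $Y$, up to a map with acyclic fibers. The ratio space of a log scheme compares the orders of vanishing of sections of the log structure. We compare those of \emph{all algebraic functions}. This gives a space $Y_{[:]}$ with an \'etale topos for any normal variety $Y$, with no choice of a log structure or a resolution. If $Y$ is smooth, $Y_{[:]}$ has the cohomology of $Y$. If $Y$ is a Baily--Borel compactification, we obtain
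$$X^{\RBS}\longleftarrow Y^{\an}_{[:]}\longrightarrow Y_{[:],\et},$$
where the left map has acyclic fibers and the right map satisfies GAGA (Theorem \ref{t:main}). A variant of the topos gives $X^{\BS}$. Hence, for every Shimura variety, the profinite homotopy types of $X^{\RBS}$, of $X^{\BS}$ and of their closed faces are defined over the reflex field. In particular the Galois group acts on their cohomology with $\Z_\ell$ and torsion coefficients, compatibly with the Hecke action (Theorem \ref{t:sh}).

Section \ref{s:def} contains the definitions and the statements. Sections \ref{s:topos}--\ref{s:smooth} develop the theory for arbitrary varieties. The comparison with $X^{\RBS}$ occupies Sections \ref{s:map} and \ref{s:fib}, and the arithmetic consequences are drawn in Section \ref{s:gal}.

Our definition of ratios is modeled on \cite{KNU1} and \cite{KNU3}. Limits of $\log|f|/\log|g|$ go back to Morgan and Shalen \cite{MS}; for their relation to Satake compactifications see \cite{OO}. That spaces of valuations carry the weight zero part of cohomology is an idea of Berkovich \cite{B}, applied to Shimura varieties by Harris \cite{H}. For the use of absolute integral closures to make \'etale cohomology Zariski, see \cite{S}. The two main results that we import are Thuillier's retraction (see \ref{l:tube}) and the continuous map of \cite{KNU2} (see \ref{knu}).

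\bigskip

\noindent Convention.
Fields have characteristic zero. A variety is an integral separated scheme of finite type over a field $k$; constructions are extended to finite disjoint unions. Valuations are additive, and compact spaces are Hausdorff.

A \emph{coefficient sheaf} is a sheaf of sets (for $H^0$), of groups with locally finite stalks (for $H^0$, $H^1$), or of torsion abelian groups (for all $H^m$). A morphism $u$ of topoi is a \emph{cohomological equivalence} if $H^m(\cF)\to H^m(u^*\cF)$ is bijective for all coefficient sheaves $\cF$ on the target. Such a morphism induces an equivalence of profinite homotopy types (\cite{AM} \S4, \cite{L} Appendix E).

A compact space is \emph{acyclic} if it has the cohomology of a point with coefficients in every set, group, and abelian group. Such a space is non-empty. Contractible compact spaces are acyclic, and so are cofiltered limits of acyclic spaces. By the topological proper base change theorem, a map of compact spaces with acyclic fibers preserves the cohomology of every sheaf on the target. In particular its source is acyclic if and only if its target is. If the fibers are acyclic only for finite coefficients, the map is still a cohomological equivalence.

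\section{Ratio spaces of varieties, main theorems}\label{s:def}

\begin{para}\label{ratio}
For elements $\alpha,\beta\ge0$ of a totally ordered abelian group, not both zero, put
$$(\alpha:\beta)=\inf\{m/n\mid m,n\ge 1,\ n\alpha\le m\beta\}\in[0,\infty].$$
Let $B$ be a local domain. A valuation $w$ of its fraction field which dominates $B$ defines a function $r_w(f,g)=(w(f):w(g))$ on the pairs of non-zero elements of $B$ which are not both units. Let $R(B)$ be the set of these functions, with the topology of pointwise convergence. We define $r_w(\fa,\fb)$ for finitely generated ideals by the same formula.

The set of all such $w$ is compact for the constructible topology, and $w\mapsto r_w$ is continuous. So $R(B)$ is a compact quotient of this set. If $B$ is a field, $R(B)$ is a point.
\end{para}

\begin{para}\label{zar}
Let $Y$ be a normal variety with function field $K$. Let $\bar Y$ be its normalization in an algebraic closure $\bar K$, and let $G=\Gal(\bar K/K)$. Define
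$$\bar Y_{[:]}=\{\xi=(y,r)\mid y\in\bar Y,\ r\in R(\cO_{\bar Y,y})\}.$$
For an open set $U\subset \bar Y$ and non-zero $f,g\in\cO(U)$, let $V(f,g)$ be the set of $(y,r)$ such that $y\in U$ and either $f$ is a unit at $y$ or $r(f,g)<1$. These sets generate the \emph{Zariski topology} of $\bar Y_{[:]}$. It is the topology of \cite{KNU3} Section 2, with the monoid of all non-zero functions in place of a log structure. The group $G$ acts continuously. By a \emph{closed subset of $Y_{[:]}$} we mean a $G$-stable closed subset of $\bar Y_{[:]}$.
\end{para}

\begin{para}\label{topos}
Let $I_y\subset G$ be the inertia group of $y\in \bar Y$. For $\xi=(y,r)$, let $I_\xi$ be the stabilizer of $r$ in $I_y$. The \emph{\'etale topos} $Y_{[:],\et}$ is the category of sheaves $\cF$ on $\bar Y_{[:]}$ with a continuous equivariant action of $G$ such that $I_\xi$ acts trivially on $\cF_\xi$ for all $\xi$.

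If a dense open set $X\subset Y$ is given, let $G_X$ be the kernel of $G\to\pi_1^{\et}(X)$. The \emph{log topos} $Y_{[:],\log}$ is defined in the same way with $I_\xi\cap G_X$ in place of $I_\xi$. Locally constant sheaves on $X_{\et}$ with finite stalks define objects of it. We have morphisms
$$Y_{[:],\log}\to Y_{[:],\et}\overset{\pi}\to Y_{\et}.$$
These topoi do not depend on $\bar K$ up to canonical equivalence, and they are functorial for dominant morphisms. A closed subset $C_{[:]}$ of $Y_{[:]}$ defines closed subtopoi $C_{[:],\et}$ and $C_{[:],\log}$. The \emph{geometric fiber} at $y$ is the compact space
$$R_y=R(\cO_{\bar Y,y})/I_y .$$
\end{para}

\begin{para}\label{ex}
Example. Let $Y$ be a normal complex surface and $y$ a closed point. Then $R_y$ is the space of real semivaluations centered at $y$, up to scalars (see \ref{last}). It is a tree if $Y$ is smooth at $y$. At a Hilbert modular cusp it has the homotopy type of a circle, and this circle is what $X^{\RBS}$ attaches to the cusp. The finite coverings of the circle come from coverings of a neighborhood which are ramified at $y$, but on which every $I_\xi$ acts trivially. Thus, unlike in \cite{KNU3}, it is not enough to use \'etale $Y$-schemes.
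\end{para}

\begin{para}\label{an}
Assume that $Y$ is proper over an algebraically closed subfield $k$ of $\C$. Let $\bar Y(\C)$ be the compact space of $\C$-points of the $k$-scheme $\bar Y$. Let $\bar Y^{\an}_{[:]}$ be the set of pairs $(y,r)$, where $y\in \bar Y(\C)$ and $r$ is a ratio on the local ring of $\bar Y$ at the image of $y$. For $f,g$ as in \ref{zar}, define on the locus $|f(y)|<1$, $|g(y)|<1$ the function
$$r_{f,g}(y,r)=\begin{cases}\log|f(y)|/\log|g(y)|&\text{if }f(y)g(y)\ne0,\\ r(f,g)&\text{otherwise.}\end{cases}$$
We give $\bar Y^{\an}_{[:]}$ the weakest topology for which the projection to $\bar Y(\C)$ and all $r_{f,g}$ are continuous. It is Hausdorff, and it is compact by \ref{places}. Put $Y^{\an}_{[:]}=\bar Y^{\an}_{[:]}/G$. The fibers of $Y^{\an}_{[:]}\to Y(\C)$ are the spaces $R_y$.

The map $\bar Y^{\an}_{[:]}\to\bar Y_{[:]}$ is continuous, since the inverse image of $V(f,g)$ is $\{f\ne0\}\cup\{r_{f,g}<1\}$. The stabilizer of a point above $\xi$ is $I_\xi$. So we obtain a morphism $\epsilon:Y^{\an}_{[:]}\to Y_{[:],\et}$.
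\end{para}

The general properties of these spaces are as follows.

\begin{thm}\label{t:gen}
Let $Y$ be a normal variety.

$(1)$ For a torsion abelian sheaf $\cF$ on $Y_{[:],\et}$ and $y\in\bar Y$, we have $(R^m\pi_*\cF)_y=H^m(R_y,\cF)$ for all $m$.

$(2)$ If $Y$ is smooth, all $R_y$ are acyclic. Hence $H^m_{\et}(Y,\cF)=H^m_{\et}(Y_{[:]},\pi^*\cF)$ for all torsion abelian sheaves $\cF$ on $Y_{\et}$.

$(3)$ In the situation of $\ref{an}$, $\epsilon$ is a cohomological equivalence.
\end{thm}

\begin{para}\label{lsv}
Let $\bG$ be an adjoint group over $\Q$ whose symmetric space $D$ is Hermitian. Let $\Gamma\subset\bG(\Q)\cap\bG(\R)^0$ be a neat arithmetic subgroup, $X=\Gamma\bs D$, and let $Y$ be the Baily--Borel compactification. We have continuous maps $X^{\BS}\to X^{\RBS}\to Y(\C)$ extending the identity of $X$ (\cite{Z}, \cite{GHM}). The strata of $X^{\BS}$ and of $X^{\RBS}$ are indexed by the $\Gamma$-conjugacy classes of rational parabolic subgroups.

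Fix a model of the pair $(Y,X)$ over a countable algebraically closed subfield $k$ of $\C$, for example $k=\bar\Q$. We form the ratio spaces of this model.
\end{para}

Our main theorem is the following. It is proved in Sections \ref{s:map}--\ref{s:gal}.

\begin{thm}\label{t:main}
Let the notation be as in $\ref{lsv}$.

$(1)$ There is a unique continuous map $\phi:Y^{\an}_{[:]}\to X^{\RBS}$ over $Y(\C)$. All its fibers are acyclic.

$(2)$ For every closed union $C$ of strata of $X^{\RBS}$, there is a unique closed subset $C_{[:]}$ of $Y_{[:]}$ whose inverse image in $Y^{\an}_{[:]}$ is $\phi^{-1}(C)$. The morphisms
$$C\longleftarrow\phi^{-1}(C)\longrightarrow C_{[:],\et}$$
are cohomological equivalences.

$(3)$ The inverse image of $C$ in $X^{\BS}$ is joined to $C_{[:],\log}$ by a canonical chain of cohomological equivalences. The chain is compatible with the finite local systems on $X$.
\end{thm}

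\begin{para}\label{sh}
Now let $X$ be the canonical model, over the reflex field $k_0$, of an arbitrary Shimura variety of neat level. Let $Y$ be the canonical model of its Baily--Borel compactification (\cite{P} 12.3). Let $\cP$ be a conjugacy class of rational parabolic subgroups of the underlying group. Let $C^{\RBS}_\cP\subset X^{\RBS}$ and $C^{\BS}_\cP\subset X^{\BS}$ be the closures of the unions of the strata of type $\cP$. If $\cP$ is the class of the whole group, these are the whole compactifications.
\end{para}

\begin{thm}\label{t:sh}
Let the notation be as in $\ref{sh}$.

$(1)$ There is a canonical closed subset $C_{\cP,[:]}$ of the ratio space $Y_{[:]}$ of the $k_0$-scheme $Y$ with the following property. After the base change to $\bar\Q$, its \'etale topos has the profinite homotopy type of $C^{\RBS}_\cP$, and its log topos has that of $C^{\BS}_\cP$. In particular $\Gal(\bar\Q/k_0)$ acts on these homotopy types.

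$(2)$ For $M=\Z/n\Z$ or $\Z_\ell$, and for a finite local system $\mathcal L$ on $X_{\et}$, the group $\Gal(\bar\Q/k_0)$ acts continuously on
$$H^m(C^{\RBS}_\cP,M)\quad\text{and}\quad H^m(C^{\BS}_\cP,\mathcal L).$$
The spectral sequences of the stratifications by the types $\cP$ are equivariant.

$(3)$ These structures are compatible with the inclusions between faces, with $X^{\BS}\to X^{\RBS}\to Y(\C)$, with the change of level, and with the translations by finite adelic points of the group.
\end{thm}

\section{Quotient topoi}\label{s:topos}

This section reduces statements on the topoi of \ref{topos} to statements on topological spaces.

\begin{para}\label{quot}
Let a profinite group $G$ act continuously on a topological space $S$. An \emph{inertia family} is a closed subset $J\subset G\times S$ such that each fiber $J_s$ is a subgroup of the stabilizer of $s$ and $J_{gs}=gJ_sg^{-1}$. Let $[S/G]_J$ be the category of sheaves $\cF$ on $S$ with a continuous equivariant $G$-action such that $J_s$ acts trivially on $\cF_s$ for all $s$. It is stable under colimits and finite limits.

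A \emph{neighborhood} of $s$ is a pair $(H,V)$, where $H$ is an open subgroup, $V\ni s$ is an $H$-stable open set, and $J_t\subset H$ for all $t\in V$. Since $J$ is closed and $G\smallsetminus H$ is compact, the last condition is open in $t$. Together with the compactness of $J_s$, this gives:

\smallskip

\noindent $(*)$ Every open subset of $G\times S$ containing $J_s\times\{s\}$ contains $H\times V$ for some neighborhood $(H,V)$ of $s$.

\smallskip

\noindent By $(*)$, an element of $\cF_s$ extends to an $H$-equivariant section on some $V$, that is, to a morphism $G\times^HV\to\cF$. Hence $[S/G]_J$ is a topos generated by the objects $G\times^HV$. The stalks at the points of $S$ form a conservative family of points.

For example, $[\bar Y/G]_I=Y_{\et}$, the object $G\times^HV$ being the \'etale $Y$-scheme $V/H$. If $S$ is compact and $J_s$ is the full stabilizer, $[S/G]_J$ is the topos of $S/G$. The topoi of \ref{topos} are of this form by Lemma \ref{l:closed} below.

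A $G$-map $u:S'\to S$ with $J'_s\subset J_{u(s)}$ for all $s$ induces a morphism of topoi. We call $u$ \emph{strict} if these inclusions are equalities. Let $\nu:S\to[S/G]_J$ be the morphism for which $\nu^*$ forgets the action.
\end{para}

\begin{lem}\label{l:nu}
For a coefficient sheaf $\cF$ on $S$, $R^m\nu_*\cF$ is trivial for $m>0$, and $(\nu_*\cF)_s=\Gamma(G/J_s,\cF)$, where $\cF$ is pulled back by $g\mapsto gs$.
\end{lem}

\begin{proof}
The stalk of $R^m\nu_*\cF$ at $s$ is the colimit of the $H^m(G\times^HV,\cF)$. The map $g\mapsto[g,s]$ sends $G/J_s$ into $G\times^HV$. Suppose that its image is covered by some open sets. Apply $(*)$ at each $g\in G$ and use the compactness of $G$. We get a smaller neighborhood $(H',V')$ such that each of the finitely many disjoint pieces $gH'\times^{H'}V'$ maps into one of these open sets. So every class of positive degree dies in the colimit. For the same reason, every section over $G/J_s$, and every equality of two such sections, extends to some neighborhood.
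\end{proof}

It follows that $H^m([S/G]_J,\nu_*\cF)=H^m(S,\cF)$, that $\nu_*$ commutes with strict pullback, and that every coefficient sheaf $\cF$ on $[S/G]_J$ embeds in the coefficient sheaf $\nu_*\nu^*\cF$.

\begin{prop}\label{p:desc}
If $u:S'\to S$ is strict and is a cohomological equivalence of spaces, then $[S'/G]_{J'}\to[S/G]_J$ is a cohomological equivalence.
\end{prop}

\begin{proof}
By the above, each $\cF$ embeds in a sheaf $\cF^+$ for which $u^*$ is bijective on cohomology. For sheaves of sets, this shows first that $u^*$ is always injective on $H^0$. It is then bijective, since $\cF$ is the equalizer of $\cF^+\rightrightarrows\cF^+\sqcup_\cF\cF^+$. For abelian sheaves, use $0\to\cF\to\cF^+\to\cF^+/\cF\to0$ and the five lemma inductively.

For sheaves of groups, the injectivity on $H^1$ is the case of sets applied to sheaves of isomorphisms of torsors. A $u^*\cF$-torsor induces a $u^*\cF^+$-torsor, which is of the form $u^*Q$, together with a section of $u^*(Q/\cF)$. This section descends, which proves the surjectivity.
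\end{proof}

Applying a cohomological equivalence of this kind to direct images from a $G$-stable closed subset, we see that it remains one over that subset.

\section{Proper base change and GAGA}\label{s:gaga}

We prove Theorem \ref{t:gen} (1) and (3).

\begin{para}\label{chain}
By a \emph{germ} we mean a local ring of the normalization of a variety in an algebraic closure of its function field. Localizations and quotients of germs by prime ideals are germs. A germ is strictly henselian, and its maximal ideal $\fm$ is the radical of a finitely generated ideal $\fa$.

Let $B$ be a germ and $\fp$ a prime ideal. For $r'\in R(B_\fp)$ and $r''\in R(B/\fp)$, define $(r'*r'')(f,g)$ to be $r''(f,g)$ if $f,g\notin\fp$, and $r'(f,g)$ otherwise. This belongs to $R(B)$: compose a valuation giving $r'$ with an extension to its residue field of a valuation giving $r''$.

If $B$ is not a field, let $L(B)$ be the compact space of semivaluations $v:B\to[0,\infty]$ with $v(\fa)=1$. We also regard these as semivaluations centered at $\fm$ up to scalars. The \emph{support} of $v$ is $\fp=v^{-1}(\infty)$, and $v$ defines an element of $R(B/\fp)$. The continuous map
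$$R(B)\to L(B)\;;\; r\mapsto r(\,\cdot\,,\fa)$$
has the fiber $R(B_\fp)*v\cong R(B_\fp)$ over $v$. Indeed, if $r_w$ maps to $v$, the coarsening of $w$ by the convex subgroup generated by $w(\fa)$ dominates $B_\fp$.

By induction, every $r\in R(B)$ is uniquely of the form
$$r=v_1*\dots*v_n .$$
Here $0=\fp_0\subsetneq\dots\subsetneq\fp_n=\fm$ are primes, and $v_i$ is a real valuation of $\kappa(\fp_{i-1})$ centered at $\fp_i$, up to a scalar. We call the $\fp_i$ the \emph{primes of $r$}.
\end{para}

\begin{para}\label{Bxi}
For $\xi=(y,r)\in\bar Y_{[:]}$, let $B_\xi\subset\bar K$ be the ring generated by all $g/f$ with $\xi\in V(f,g)$. For $b\in\bar K$, the set of $\xi$ with $b\in B_\xi$ is open.

Write $r=v_1*r'$. The generators $g/f$ with $f$ or $g$ in $\fp_1$ are exactly the non-zero elements of the maximal ideal of $v_1$. The other generators lift those of the analogous ring $B_{r'}\subset\kappa(\fp_1)$. So $B_\xi$ is the inverse image of $B_{r'}$ in the valuation ring of $v_1$. By induction, $B_\xi$ is an integrally closed local ring with residue field $\kappa(y)$, and its maximal ideal $\fm_\xi$ is generated by the $g/f$ with $r(f,g)<1$. It follows that a valuation $w$ dominates $B_\xi$ if and only if it has center $y$ and $r_w=r$.
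\end{para}

\begin{lem}\label{l:closed}
The groups $I_\xi$ form an inertia family.
\end{lem}

\begin{proof}
We must prove closedness. Let $\gamma\notin I_\xi$. We claim that there is $b\in B_\xi$ with $(b-\gamma b)^{-1}\in B_\xi$. If $\gamma\notin I_y$, a suitable function on the inverse image of an affine open set of $Y$ will do. If $\gamma\in I_y$, then $\gamma$ moves $r$, so there are $f,g$ with $r(f,g)<1<r(\gamma f,\gamma g)$. Put $b=g/f$. Then $b$ and $1/\gamma b$ lie in $\fm_\xi$, and $(b-\gamma b)^{-1}=-(\gamma b)^{-1}(1-b/\gamma b)^{-1}\in B_\xi$.

For $(\gamma',\xi')$ near $(\gamma,\xi)$ we still have $b,(b-\gamma'b)^{-1}\in B_{\xi'}$. Since $I_{\xi'}$ preserves $B_{\xi'}$ and acts trivially on its residue field, $\gamma'\notin I_{\xi'}$.
\end{proof}

\begin{para}\label{places}
Let $k\subset\C$ be algebraically closed. For an extension field $\Omega$ of $k$, let $\Pl(\Omega)$ be the set of $k$-places $p:\Omega\to\mathbf P^1(\C)$. It is closed in $\mathbf P^1(\C)^\Omega$, hence compact. Let $w_p$ be the valuation of $p$.

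In the situation of \ref{an}, a place $p$ of $\bar K$ has a center in $\bar Y(\C)$ and defines the ratio $r_{w_p}$. This gives a map
$$\Pl(\bar K)\to\bar Y^{\an}_{[:]}.$$
It is surjective, because composing a valuation centered at $y$ with a $\kappa(y)$-valued place of its residue field does not change the ratio. It is continuous, because on the domain of $r_{f,g}$ the condition $r_{f,g}<t$ says that $|p(g^m/f^n)|<1$ for some $m/n<t$. Hence $\bar Y^{\an}_{[:]}$ is compact.

If $k$ and $\Omega$ are countable, the field embeddings $\Omega\to\C$ are dense in $\Pl(\Omega)$. Indeed, the $k$-generic points of a projective $k$-variety are dense among its $\C$-points, by Baire's theorem.
\end{para}

For a local subring $B\subset\bar K$, let $\ZR(B)$ be the Zariski--Riemann space of the valuation rings of $\bar K$ containing $B$, with its spectral topology. Let $\ZR_0(B)$ be the closed subset of those which dominate $B$.

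\begin{lem}\label{l:ZR}
Assume that $B$ is integrally closed with fraction field $\bar K$, or that $B=k$ is algebraically closed.

$(1)$ $\ZR_0(B)\to\ZR(B)$ is a cohomological equivalence.

$(2)$ Let $B\to\C$ be a local homomorphism. The map from the compact space of places $\bar K\to\mathbf P^1(\C)$ extending it to $\ZR_0(B)$ is a cohomological equivalence.
\end{lem}

\begin{proof}
The space $\ZR(B)$ is the limit of the normalizations $W$ in $\bar K$ of projective $B$-schemes dominated by $\Spec\bar K$. We may take $W$ to have the function field $\bar K$. Then the local rings of $W$ and of its closed fiber $W_0$ are strictly henselian, so their \'etale topoi are their Zariski topoi. Since $W$ is integral over a proper $B$-scheme and $B$ is strictly henselian, $W_0\to W$ is a cohomological equivalence by the proper base change theorem (\cite{SGA4} XII 5). So is $W_0(\C)\to W_0$, by the same theorem and Artin's comparison theorem (\cite{SGA4} XVI 4). Now pass to the limit, using the continuity of cohomology for spectral spaces and for compact spaces.
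\end{proof}

\begin{prop}\label{p:rho}
Let $\ZR$ be the space of valuations of $\bar K$ with a center on $\bar Y$, and let $\rho:\ZR\to\bar Y_{[:]}$ be the natural map. For a coefficient sheaf $\cF$, we have $\cF=\rho_*\rho^*\cF$, and $R^m\rho_*\rho^*\cF$ is trivial for $m>0$. The same holds after localizing $\bar Y$ at a point.
\end{prop}

\begin{proof}
Over the open set on which $f,g$ are given, we have
$$\rho^{-1}V(f,g)=\bigcup_{n\ge1}\{w\mid (n+1)w(f)\le nw(g)\}\subset\{w\mid w(f)\le w(g)\}.$$
So $\rho$ is continuous. If $\xi\in V(f,g)$, then $\xi\in V(f^{n+1},g^n)$ for some $n$. Hence the inverse images of the neighborhoods of $\xi$ form a fundamental system of neighborhoods of $\ZR(B_\xi)$. The latter is an intersection of quasi-compact open sets. Therefore
$$(R^m\rho_*\rho^*\cF)_\xi=H^m(\ZR(B_\xi),\rho^*\cF).$$
By \ref{Bxi}, $\ZR_0(B_\xi)=\rho^{-1}(\xi)$, and on this set $\rho^*\cF$ is the constant sheaf $\cF_\xi$. Applying Lemma \ref{l:ZR} (1) twice, we see that the stalk is $H^m(\ZR(B_\xi),\cF_\xi)$. Since $\ZR(B_\xi)$ is irreducible, this is $\cF_\xi$ for $m=0$ and is trivial otherwise.
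\end{proof}

\begin{para}\label{pbc}
We prove Theorem \ref{t:gen} (1). Let $B=\cO_{\bar Y,y}$ and let $\bar\pi:\bar Y_{[:]}\to\bar Y$ be the projection. For a torsion sheaf $\cF_0$ on $\bar Y_{[:]}$, Proposition \ref{p:rho} and Lemma \ref{l:ZR} (1) give
$$(R^m\bar\pi_*\cF_0)_y=H^m(\ZR(B),\rho^*\cF_0)=H^m(\ZR_0(B),\rho^*\cF_0)=H^m(R(B),\cF_0).$$
In the last step we applied Proposition \ref{p:rho} over $\Spec B$ to a sheaf supported on the closed fiber.

Now let $J$ be either of the two inertia families in \ref{topos}, and let $\pi$ denote the projection of the corresponding topos to $Y_{\et}$. We claim that
\begin{equation}\label{e:pbc}
(R^m\pi_*\cF)_y=H^m([R(B)/I_y]_J,\cF).
\end{equation}
Put $S=G\times^{I_y}R(B)$. Then $[R(B)/I_y]_J=[S/G]_J$, and $S\to\bar Y_{[:]}$ is strict. By dimension shifting, we may assume that $\cF=\nu_*\cF_0$. By Lemma \ref{l:nu}, the left side of \eqref{e:pbc} is then $\Gamma(G/I_y,R^m\bar\pi_*\cF_0)$, and the right side is $H^m(S,\cF_0)$. These agree by the previous paragraph and the topological proper base change theorem for $S\to G/I_y$. For $J=I$, the topos $[R(B)/I_y]_J$ is that of $R_y$.
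\end{para}

\begin{para}\label{gaga}
We prove Theorem \ref{t:gen} (3). As $Y$ is proper, $\ZR=\ZR(k)$. The maps $\Pl(\bar K)\to\ZR\to\bar Y_{[:]}$ are cohomological equivalences by Lemma \ref{l:ZR} (2) and Proposition \ref{p:rho}. The fiber of $\Pl(\bar K)\to\bar Y^{\an}_{[:]}$ at a point above $\xi$ is the space of places extending $B_\xi\to\kappa(y)\to\C$. By Lemma \ref{l:ZR}, it has the same cohomology with finite coefficients as the irreducible space $\ZR(B_\xi)$. So this map is a cohomological equivalence, too. Hence $\bar Y^{\an}_{[:]}\to\bar Y_{[:]}$ is one. By Proposition \ref{p:desc},
\begin{equation}\label{e:gaga}
[\bar Y^{\an}_{[:]}/G]_J\to[\bar Y_{[:]}/G]_J
\end{equation}
is a cohomological equivalence for both families $J$. For $J=I$, this is $\epsilon$.
\end{para}

\section{Ratios at a smooth point}\label{s:smooth}

We prove Theorem \ref{t:gen} (2) in a stronger form, which is suited to induction.

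\begin{para}\label{last}
Let $y\in\bar Y$ and $B=\cO_{\bar Y,y}$. A closed subgroup $H\subset G$ is \emph{admissible for $y$} if it fixes $y$ and contains $I_y$. Then $A=B^H$ is a noetherian henselian local ring, and it is a filtered colimit of local rings of \'etale $Y$-schemes. For $H=I_y$ it is the strict henselization (\cite{R} Chapter X).

Define $L(A)$ as in \ref{chain}, with $\fa=\fm_A$. Primes of $B$ over a prime of $A$ are conjugate, and so are the extensions of a valuation to a normal field extension. Hence $L(B)/H=L(A)$. By \ref{chain} we get a continuous map
$$R(B)/H\to L(A).$$
Let $v\in L(B)$ have support $\fp$ and stabilizer $H_v$. The fiber over the class of $v$ is $R(B_\fp)/H_v$. The inertia group $I_\fp$ acts trivially on $B/\fp$, so it lies in $I_y$ and fixes $v$. Thus $H_v$ is admissible for $\fp$.
\end{para}

\begin{lem}\label{l:tube}
Let $A$ be as in $\ref{last}$, let $S$ be a separated $A$-scheme of finite type, and let $W$ be a non-empty connected locally closed subscheme of the closed fiber. Assume that, near $W$, the scheme $S$ is regular and $W$ is the intersection of divisors $E_1,\dots,E_n$ with simple normal crossings. Let $a_i\in(0,\infty]$. Then the space $\Theta$ of real semivaluations $v$ on $S$ with center in $W$ and $v(E_i)=a_i$ for all $i$ is compact and acyclic.
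\end{lem}

\begin{proof}
We use the following theorem of Thuillier (\cite{T} Section 3, Theorem 3.26). Let $S'$ be a smooth variety over a trivially valued perfect field, with a simple normal crossing divisor $\sum E_i$. The compact space of semivaluations with a center on $S'$ has a strong deformation retraction onto its skeleton. The retraction records the stratum containing the center and the values $v(E_i)$. These data are constant along the homotopy, which is given in toric charts by the action of points of the unit torus. So each fiber of the retraction is contractible.

Write $A$ as the colimit of local rings $A_\alpha$ of \'etale $Y$-schemes. The data descend to $A_\alpha$ for large $\alpha$, and $\Theta=\varprojlim\Theta_\alpha$. Each $A_\alpha$ is the local ring at a closed point of a variety over some subfield of $A_\alpha$. After spreading out and shrinking around $W_\alpha$, the space $\Theta_\alpha$ is a fiber of Thuillier's retraction.
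\end{proof}

\begin{prop}\label{p:smooth}
If $y$ lies over a smooth point of $Y$ and $H$ is admissible for $y$, then $R(B)/H$ is acyclic.
\end{prop}

\begin{proof}
We use induction on $d=\dim B$, the case $d=0$ being trivial. The fibers of $R(B)/H\to L(A)$ are acyclic by \ref{last} and the induction hypothesis. Let $t_1,\dots,t_d$ be a regular system of parameters of $A$. The map
$$v\mapsto[\,1/v(t_1):\dots:1/v(t_d)\,]$$
from $L(A)$ to the $(d-1)$-simplex has acyclic fibers by Lemma \ref{l:tube}. So $L(A)$ is acyclic.
\end{proof}

This and Theorem \ref{t:gen} (1) prove Theorem \ref{t:gen} (2).

\section{The map to the reductive Borel--Serre compactification}\label{s:map}

In this section and the next, the notation is as in \ref{lsv}. We allow $D$ to be a point. We construct $\phi$ and give a recursive formula for it. For the standard facts in \ref{rbs} and \ref{tor}, see \cite{AMRT} Chapters III and IV, \cite{GHM}, \cite{GT} and \cite{P}.

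\begin{para}\label{rbs}
Write $\bG=\prod\bG_i$ with $\bG_i$ simple over $\Q$, and $D=\prod D_i$. Let $F=\prod F_i\ne D$ be a rational boundary component and $P_F$ its normalizer. The center $U_F$ of the unipotent radical of $P_F(\R)$ contains the open self-adjoint cone $C_F=\prod_{F_i\ne D_i}C_{F_i}$. Let $A_F$ be the group of dilations of the factors of $C_F$. The quotient of $D$ by the unipotent radical is $F\times C_F$.

Write $X^{\RBS}=\Gamma\bs\hat D$, and let $\hat F$ be the analogue of $\hat D$ for $F$. The stratum of $\hat D$ belonging to $P_F$ is $F\times C_F/A_F$, and its closure contains $\hat F\times C_F/A_F$.

A proper rational parabolic subgroup of $\bG_i$ is the normalizer of a unique chain $F_{i,1}>F_{i,2}>\cdots$ of proper rational boundary components of $D_i$. The stratum of a parabolic subgroup $\prod P_i$ lies in $\hat F\times C_F/A_F$ if and only if each $F_i$ is either $D_i$ or the largest member $F_{i,1}$ of the chain of $P_i$.

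Let $\Gamma'_F$ be the centralizer of $U_F$ in $\Gamma\cap P_F$. The variety $X_F=\Gamma'_F\bs F$ is again of the kind in \ref{lsv}. It is finite \'etale over the smooth stratum $Z_F=(\Gamma\cap P_F)\bs F$ of $Y$, and its Baily--Borel compactification $Y_F$ is finite over $Y$. For $c\in C_F$, the inclusion of $\hat F\times\{A_Fc\}$ induces a continuous map over $Y(\C)$
$$\iota_c:X_F^{\RBS}\to X^{\RBS}.$$
\end{para}

\begin{para}\label{tor}
Choose a smooth projective toroidal compactification $T\to Y$ whose boundary $\partial T=\sum E_i$ has simple normal crossings and connected intersections. Choose one cone $\sigma$ in each $\Gamma$-orbit of non-zero cones. Its interior $\sigma^\circ$ lies in a unique $C_F$. We write $X_\sigma$, $Y_\sigma$, $Z_\sigma$ for $X_F$, $Y_F$, $Z_F$.

The stratum $T_\sigma$ of $T$ has a smooth surjection $\pr:T_\sigma\to X_\sigma$ with connected fibers. It extends to $\overline{T_\sigma}\to Y_\sigma$, and this is the Stein factorization of $\overline{T_\sigma}\to Y$. The divisors $E_i\supset T_\sigma$ correspond to the primitive generators $e_i$ of $\sigma$. We denote their local equations by $q_i$. The dual complex of $\partial T$ is
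$$\Delta=\bigsqcup_\sigma\sigma^\circ/\R_{>0}=\Gamma\bs\bigsqcup_FC_F/\R_{>0}.$$
We write its points as $c=\sum c_ie_i$ with $\sum c_i=1$.
\end{para}

\begin{lem}\label{l:field}
The variety $T$, its strata, and the morphisms $\overline{T_\sigma}\to Y_\sigma\to Y$ are defined over $k$.
\end{lem}

\begin{proof}
The space of $m$-canonical forms on $X$ with logarithmic poles along $\partial T$ does not depend on the normal crossing compactification. So it is stable under $\Aut(\C/k)$. For suitable $m$ it generates $\cO(m(K_T+\partial T))$ (\cite{M} Proposition 3.4). Hence the log discrepancy with respect to $(T,\partial T)$ is an $\Aut(\C/k)$-invariant function on divisorial valuations. The valuations of log discrepancy zero are monomial, so they are countable in number, and they include the $\ord_{E_i}$.

Now $T$ is the normalized blow-up of an ideal $\{f\in\cO_Y\mid\ord_{E_i}f\ge a_i\text{ for all }i\}$ (\cite{AMRT} IV.2). This ideal has only countably many conjugates. As $k$ is countable and algebraically closed, the ideal is defined over $k$. The strata and the Stein factorizations descend with $T$.
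\end{proof}

Thus $(Y_\sigma,X_\sigma)$ is again in the situation of \ref{lsv}.

\begin{lem}\label{l:simplex}
$(1)$ The maps $\iota_c$ are injective.

$(2)$ For $s\in X^{\RBS}\smallsetminus X$, the set $\Delta_s$ of all $c\in\Delta$ such that $s$ is in the image of $\iota_c$ is homeomorphic to a simplex.
\end{lem}

\begin{proof}
Suppose that $\gamma\in\Gamma\cap P_F$ preserves $A_Fc$. It preserves a lattice in each factor of $U_F$, hence the characteristic function of each $C_{F_i}$. This function is homogeneous of non-zero degree, so $\gamma c=c$. Then $\gamma$ has finite order on $U_F$, and $\gamma\in\Gamma'_F$ by neatness.

(1) If $\gamma\in\Gamma$ carries a point of $\hat F\times\{A_Fc\}$ to another, then $P_F$ and $\gamma P_F\gamma^{-1}$ contain a common parabolic subgroup. So $\gamma\in P_F$, and $\gamma\in\Gamma'_F$ by the above.

(2) Lift $s$ to $\hat D$, and let $\prod P_i$ be its parabolic subgroup. For each $i$ with $P_i\ne\bG_i$, the lift determines a ray $\R_{>0}c^{(i)}$ in $C_{F_{i,1}}$. By \ref{rbs}, the lift lies in $\hat F\times\{A_Fc\}$ exactly when $c=\sum t_ic^{(i)}$ with $t_i\ge0$ not all zero, and $F$ is the component with $c\in C_F$. So $\Delta_s$ is the image of a simplex. The map from this simplex is injective, by the first paragraph and because $\Gamma$ preserves the factors. It is continuous because the simplex lies in a rational polyhedral cone, which is covered by finitely many cones of the fan.
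\end{proof}

\begin{para}\label{knu}
Let $T^{\mathrm{rat}}$ be the ratio space of the log analytic space $T(\C)$ (\cite{KNU1} 4.2). Its points are pairs $(t,r)$, where $r$ is a ratio on the monoid generated by the $q_i$ which vanish at $t$. It is compact, and its topology is determined by the projection and the functions $r_{q_i,q_j}$, defined as in \ref{an}. We use the following theorem (\cite{KNU2} 3.3):
\begin{center}
\emph{The identity of $X$ extends to a continuous map $\psi:T^{\mathrm{rat}}\to X^{\RBS}$.}
\end{center}
For $t\in T_\sigma(\C)$ and $c\in\sigma^\circ$, let $(t,c)\in T^{\mathrm{rat}}$ be the point with $r(q_i,q_j)=c_i/c_j$. Then
\begin{equation}\label{e:lim}
\psi(t,c)=\iota_c(\pr(t)).
\end{equation}
In fact, let $z\in \exp(U_F\otimes\C)D$ represent $t$. The point $\exp(\sqrt{-1}\,uc)z$ lies in $D$ for large real $u$, and $-\log|q_i|$ there is a fixed multiple of $uc_i$ up to a bounded term. So its image in $X$ tends to $(t,c)$ as $u\to\infty$. Its image in $F\times C_F$ has the form $(z_F,z_C+uc)$, where $z_F$ represents $\pr(t)$. So it tends to $(z_F,A_Fc)$ in $\hat D$.
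\end{para}

\begin{para}\label{phix}
Let $\Omega$ be a countable extension field of $k$ and let $x\in X(\Omega)$. A place $p\in\Pl(\Omega)$ has a center $t\in T(\C)$, and $w_p$ gives a ratio of the $q_i$ vanishing at $t$. The resulting map $\Pl(\Omega)\to T^{\mathrm{rat}}$ is continuous, by the computation in \ref{places}. Composing it with $\psi$, we get a continuous map
$$\phi_x:\Pl(\Omega)\to X^{\RBS}.$$
It lies over $Y(\C)$, and it is compatible with extensions of $\Omega$.

Assume that $t\in\partial T$. Let $O$ be the valuation ring of $w=w_p$, so that $x\in T(O)$. Let $\fq\subset O$ be the radical of the ideal of $\partial T$. The point $\fq$ defines $t_1\in T_\sigma(\kappa(\fq))$ for some $\sigma$, and
\begin{equation}\label{e:c}
c=\sum_i\bigl(w(E_i):w(\partial T)\bigr)e_i
\end{equation}
lies in $\sigma^\circ$. Put $x_1=\pr(t_1)$, and let $p_1$ be the place induced by $p$ on $\kappa(\fq)$.
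\end{para}

\begin{lem}\label{l:rec}
We have $\phi_x(p)=\iota_c(\phi_{x_1}(p_1))$, where $\phi_{x_1}$ is formed for $X_\sigma$.
\end{lem}

\begin{proof}
For $p'\in\Pl(\kappa(\fq))$, let $\tilde p'$ be the composite of $p'$ with the place $\Omega\to\kappa(\fq)\cup\{\infty\}$ of $O_\fq$. Then $p=\tilde p_1$. The two maps $p'\mapsto\phi_x(\tilde p')$ and $p'\mapsto\iota_c(\phi_{x_1}(p'))$ are continuous. If $p'$ is a field embedding, $\tilde p'$ has the image $(p'(t_1),c)$ in $T^{\mathrm{rat}}$, so they agree at $p'$ by \eqref{e:lim}. The embeddings are dense by \ref{places}.
\end{proof}

\begin{para}\label{jump}
Let $B$ be a germ over $k$, and let $x\in Y(B)$ send the generic point into $X$ and the closed point outside $X$. For $r=v_1*\dots*v_n\in R(B)$, let $j$ be the least index such that $\fp_j$ does not lie over $X$. We call $v_j$ the \emph{jump} of $r$.

The center of $v_j$ on $T$ lies in some $T_\sigma$, and the formula \eqref{e:c} for $v_j$ defines a point $\ell(r)\in\sigma^\circ$. The image of this center in $X_\sigma$ is algebraic over $\kappa(\fp_j)$, since $Y_\sigma\to Y$ is finite. As $B/\fp_j$ is integrally closed in an algebraically closed field, this image extends to a point
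$$x_1\in Y_\sigma(B/\fp_j).$$
Put $r_1=v_{j+1}*\dots*v_n\in R(B/\fp_j)$.

Let $w$ be any valuation with $r_w=r$. The ideals of $\partial T$ and of $Y\smallsetminus X$ have the same radical $\fq$ in the valuation ring of $w$. So $w(\partial T)$ lies in the archimedean class which corresponds to $v_j$, and $\fq\cap B=\fp_j$. Hence \eqref{e:c} for $w$ gives $\ell(r)$, the point $x_1$ is the one defined by $\fq$, and the valuation induced on $\kappa(\fp_j)$ has the ratio $r_1$. In particular, by \ref{ratio}, the map $\ell:R(B)\to\Delta$ is continuous.

Now fix a local $k$-homomorphism $B\to\C$, and let $p$ be a place extending it. By Lemma \ref{l:rec} and induction on $\dim B$, the point $\phi_x(p)$ depends only on $r=r_{w_p}$, and
\begin{equation}\label{e:rec}
\phi_x(r)=\iota_{\ell(r)}(\phi_{x_1}(r_1)).
\end{equation}
The induction ends when the closed point maps into $X$; then $\phi_x(r)$ is its image in $X(\C)$.
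\end{para}

\begin{para}\label{phi}
Take for $x\in X(\bar K)$ the generic point. By \ref{jump}, $\phi_x$ factors through the quotient map $\Pl(\bar K)\to\bar Y^{\an}_{[:]}$. It is $G$-invariant, since it depends only on the restriction of a place to $K$. This defines the continuous map
$$\phi:Y^{\an}_{[:]}\to X^{\RBS}$$
over $Y(\C)$. It is unique, because the inverse image of $X$ is dense by \ref{places}. In particular it does not depend on $T$.
\end{para}

\begin{para}\label{strata}
We prove Theorem \ref{t:main} (2), granting (1). For a boundary stratum $Z$ of $Y$, let $C(Z)\subset\bar Y_{[:]}$ be the set of $(y,r)$ such that one of the primes of $r$ lies over $Z$. Let $\fa$ and $\fb$ be the ideals of $\overline Z$ and of $\overline Z\smallsetminus Z$. Then $C(Z)$ is defined by the conditions that $y$ lies over $\overline Z$ and $r(\fa,\fb)=\infty$. Its complement is locally $\bigcup_{f,n}\bigcap_gV(f,g^n)$, where $f$ and $g$ run over generators of $\fa$ and $\fb$. So $C(Z)$ is closed.

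By \eqref{e:rec}, $\phi(y,r)$ lies in the stratum of $P_{F_1}\cap\dots\cap P_{F_h}$ for a chain $F_1>\dots>F_h$, where the $Z_{F_j}$ are the boundary strata containing a prime of $r$. This intersection lies in a maximal parabolic subgroup $Q$ if and only if one of the $P_{F_j}$ does. So, if $C_Q$ is the closure of the stratum of $Q$, then $\phi^{-1}(C_Q)$ is the inverse image of the finite union
\begin{equation}\label{e:face}
\bigcup_{P_F\subset Q}C(Z_F).
\end{equation}

For an arbitrary $P$, the closure $C_P$ is open and closed in $\bigcap_{Q\supset P}C_Q$, because the closures of different strata of the same type are disjoint. By Theorem \ref{t:gen} (3) for $H^0$, it also comes from a closed subset of $Y_{[:]}$. Taking unions, we obtain $C_{[:]}$ for every $C$. It is unique because $\bar Y^{\an}_{[:]}\to\bar Y_{[:]}$ is surjective, $k$ being countable. The last assertion of (2) follows from (1) and Theorem \ref{t:gen} (3).
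\end{para}

\section{Acyclicity of the fibers}\label{s:fib}

We complete the proof of Theorem \ref{t:main} (1). We first treat the ratios which stay over one stratum after their jump, by removing the last valuation $v_n$. The general case is then reduced to $X_\sigma$ by removing the first valuations.

\begin{prop}\label{p:one}
Let $c\in\sigma^\circ$. Let $y\in\bar Y$ lie over $Z_\sigma$, let $B=\cO_{\bar Y,y}$, and let $H$ be admissible for $y$. Let $b\in X_\sigma(\kappa(y))$ be a lifting of $y$ which is fixed by $H$. Let $\Phi(y,c,b)$ be the set of $r\in R(B)$ such that $\ell(r)=c$ and the closed point of $x_1$ is $b$. Then $\Phi(y,c,b)/H$ is compact and acyclic.
\end{prop}

\begin{proof}
Write $\Phi=\Phi(y,c,b)$. Choose a $k$-embedding $\kappa(y)\to\C$. By \eqref{e:rec} and Lemma \ref{l:simplex} (1), $\Phi$ is defined by $\ell(r)=c$ and $\phi(y,r)=\iota_c(b)$. So it is closed.

We use induction on $\dim B$. Let $A=B^H$, and let $A_Z$ be the quotient of $A$ by the ideal of $Z_\sigma$. It is a regular local ring. Let $W\subset T\times_Y\Spec A$ be the fiber of $T_\sigma\to X_\sigma$ over $b$. It is smooth and connected over the residue field of $A$.

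Let $v$ be the last valuation of some $r\in\Phi$. Either $v$ is the jump, or its support lies over $Z_\sigma$. So $\Phi/H\to L(A)$ has its image in
$$\Lambda=\Lambda^\circ\sqcup L(A_Z).$$
Here $\Lambda^\circ$ is the set of $v$ with support over $X$ and center in $W$ such that $v(q_i)=\lambda c_i$ for some $\lambda\in(0,\infty)$, and $L(A_Z)$ is empty if $A_Z$ is a field.

Let $v\in L(B)$ lie over a point of $\Lambda$ and have the support $\fp$. If this point is in $\Lambda^\circ$, the fiber over it is $R(B_\fp)/H_v$, which is acyclic by Proposition \ref{p:smooth}. If it is in $L(A_Z)$, there is a unique lifting $\Spec(B/\fp)\to X_\sigma$ through $b$, because $X_\sigma\to Z_\sigma$ is finite \'etale. Its generic point $b'$ is fixed by $H_v$. The fiber is $\Phi(\fp,c,b')/H_v$, which is acyclic by induction. Thus $\Lambda$ is the image of $\Phi/H$, it is compact, and it remains to prove that it is acyclic.

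Extend $\lambda$ to $\Lambda$ by the value $\infty$ on $L(A_Z)$. For every valuation $w$ with $r_w\in\Phi$, the value of $\lambda$ at the image of $r_w$ is $(w(\partial T):w(\fm_A))$. So $\lambda$ is continuous by \ref{ratio}. Let $t_1,\dots,t_d\in A$ lift a regular system of parameters of $A_Z$. We get a continuous map from $\Lambda$ to the $d$-simplex,
$$v\mapsto[\,1/\lambda(v):1/v(t_1):\dots:1/v(t_d)\,].$$
If the first coordinate is zero, the fiber is a space $\Theta$ of Lemma \ref{l:tube} for $S=\Spec A_Z$. If it is not zero, the fiber consists, after scaling, of all semivaluations on $S=T\times_Y\Spec A$ with center in $W$ and with prescribed values on the $q_i$ and the $t_j$. Here we use that $T\to Y$ is an isomorphism over $X$. Since $T_\sigma\to Z_\sigma$ is smooth, the $q_i$ and $t_j$ define divisors with simple normal crossings whose intersection is $W$ near $W$. So Lemma \ref{l:tube} applies again. All fibers are acyclic, and hence $\Lambda$ is acyclic.
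\end{proof}

\begin{para}\label{red}
We now prove that $\phi^{-1}(s)$ is acyclic for all $s\in X^{\RBS}$, by induction on $\dim X$. Choose $y\in\bar Y(\C)$ over the image of $s$, and put $B=\cO_{\bar Y,y}$ and $I=I_y$. Then $\phi^{-1}(s)\subset R(B)/I$. If $s\in X$, this is an equality and Proposition \ref{p:smooth} applies.

Let $s\notin X$. By \eqref{e:rec}, $\ell$ maps $\phi^{-1}(s)$ into $\Delta_s$. By Lemma \ref{l:simplex} (2), it suffices to prove that the fiber over each $c\in\Delta_s$ is acyclic. Let $c\in\sigma^\circ$, write $s=\iota_c(s_\sigma)$, and let $y_\sigma\in Y_\sigma(\C)$ be the image of $s_\sigma$. This fiber is $\Phi/I$, where
$$\Phi=\{r\in R(B)\mid\ell(r)=c,\ \phi_{x_1}(r_1)=s_\sigma\}.$$
If $y_\sigma\in X_\sigma$, it is acyclic by Proposition \ref{p:one}. From now on we assume that $y_\sigma\notin X_\sigma$.
\end{para}

\begin{para}\label{tail}
Let $A=B^I$, let $A_\sigma$ be the strict henselization of $Y_\sigma$ at $y_\sigma$, and put
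$$B'=B\otimes_AA_\sigma .$$
This is a local ring, finite over $B$, and $(B')^I=A_\sigma$ by averaging. For a prime $\fz$ of $B'$ over $\fp\subset B$, we have $B'/\fz=B/\fp$. Let $\fj\subset B'$ be generated by the ideal of $Y_\sigma\smallsetminus X_\sigma$.

A \emph{tail} is a pair $(\fz,r)$, where $\fz$ is a prime of $B'$ over $X_\sigma$ and $r\in R(B'/\fz)$. By \ref{jump} for $X_\sigma$, it has a value in $X_\sigma^{\RBS}$. Deleting the valuations which precede its jump gives another tail with the same value, which we call its \emph{reduction}. Let $\cT$ be the set of reduced tails with value $s_\sigma$.

Consider the numbers $r(\fa,\fb)$, where $\fa,\fb$ are finitely generated proper ideals of $B'$ containing a power of $\fj$. They do not change under reduction. They determine a reduced tail: we have $f\in\fz$ if and only if $r((f)+\fj^n,\fj)=n$ for all $n$, and for non-units $f,g\notin\fz$ we have $r(f,g)=r((f)+\fj^n,(g)+\fj^n)$ for large $n$. We give $\cT$ the Hausdorff topology defined by these numbers. The group $I$ acts continuously on it.

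For $r\in\Phi$, the point $x_1$ has the closed point $y_\sigma$, so it defines a surjection $B'\to B/\fp_j$. Thus $(x_1,r_1)$ is a tail. Taking its reduction, we get an $I$-map $\alpha:\Phi\to\cT$.
\end{para}

\begin{lem}\label{l:alpha}
The map $\alpha$ is continuous, and $\Phi/I\to\cT/I$ has acyclic fibers.
\end{lem}

\begin{proof}
The scheme $E=\overline{T_\sigma}\times_{Y_\sigma}\Spec B'$ is open and closed in $\overline{T_\sigma}\times_Y\Spec B$. So it is a finitely presented closed subscheme of $T_B=T\times_Y\Spec B$. For $\fa$ as in \ref{tail}, let $\fa^\sharp\subset\cO_{T_B}$ be the inverse image of $\fa\cO_E$. It is of finite type.

Let $w$ be a valuation with $r_w\in\Phi$, and let $O\supset\fq$ be as in \ref{phix}. The point $\Spec(O/\fq)\to T_B$ factors through $E$, and $\fa^\sharp O$ maps onto the ideal $\fa(O/\fq)$. The latter is non-zero, since $\fa$ contains a power of $\fj$ and $\fq$ maps into $X_\sigma$. Hence the number attached to $(\fa,\fb)$ by the tail of $r_w$ is $(w(\fa^\sharp):w(\fb^\sharp))$. This is continuous in $w$ for the constructible topology. By \ref{ratio}, $\alpha$ is continuous.

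Let $\tau=(\fz,r)\in\cT$. Let $\fp=\fz\cap B$, and let $b\in X_\sigma(\kappa(\fp))$ be the point defined by $\fz$. Then $\alpha^{-1}(\tau)=\Phi(\fp,c,b)*r$. The stabilizer $I_\tau$ is admissible for $\fp$ and fixes $b$. So the fiber $\alpha^{-1}(\tau)/I_\tau$ is acyclic by Proposition \ref{p:one}.
\end{proof}

\begin{para}
By Lemma \ref{l:alpha}, $\cT$ is compact, and it remains to prove that $\cT/I$ is acyclic.

Let $B_\sigma$ be the quotient of $B'$ by a prime over the zero ideal of $A_\sigma$. It is the integral closure of $A_\sigma$ in an algebraic closure of its fraction field, that is, a local ring of $\bar Y_\sigma$ above $y_\sigma$. Let $I_\sigma=\Aut(B_\sigma/A_\sigma)$ be the inertia group. Let $\Phi_\sigma\subset R(B_\sigma)$ be the set of ratios with value $s_\sigma$. Then $\Phi_\sigma/I_\sigma$ is the fiber over $s_\sigma$ of the map $\phi$ for $X_\sigma$. It is acyclic by the induction hypothesis.

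The groups $I$ and $I_\sigma$ act on $B'$ and $B_\sigma$ with the same ring of invariants $A_\sigma$. Each of them is transitive on the primes over a given prime $z$ of $A_\sigma$, and the stabilizer of such a prime surjects onto $\Gal(\overline{\kappa(z)}/\kappa(z))$. Therefore every $I$-orbit of tails contains a tail on $B_\sigma$, and two tails on $B_\sigma$ are $I$-conjugate if and only if they are $I_\sigma$-conjugate.

Hence reduction defines a continuous map $\Phi_\sigma/I_\sigma\to\cT/I$, whose fiber over the class of a tail $\tau=(\fz,r)$ on $B_\sigma$ is
$$R((B_\sigma)_\fz)/(I_\sigma)_\tau .$$
Since $\fz$ lies over the smooth variety $X_\sigma$, this is acyclic by Proposition \ref{p:smooth}. So $\cT/I$ is acyclic. This completes the proof of Theorem \ref{t:main} (1), and hence of (2).
\end{para}

\section{Borel--Serre compactification and Galois actions}\label{s:gal}

\begin{para}
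We prove Theorem \ref{t:main} (3). Let $\Pi=G/G_X=\pi_1^{\et}(X)$, the profinite completion of $\Gamma$. For a normal subgroup $\Gamma'\subset\Gamma$ of finite index, the covering $X'=\Gamma'\bs D$ is defined over $k$, and its Baily--Borel compactification $Y'$ is the normalization of $Y$ in it. Let $\tilde X^{\BS}$, $\tilde X^{\RBS}$ and $\tilde R$ be the limits of $X'^{\BS}$, $X'^{\RBS}$ and $Y'^{\an}_{[:]}$ over all $\Gamma'$. Then $\tilde R=\bar Y^{\an}_{[:]}/G_X$. We have $\Pi$-maps
$$\tilde X^{\BS}\to\tilde X^{\RBS}\leftarrow\tilde R .$$

The fibers of the right map are limits of acyclic spaces, by Theorem \ref{t:main} (1) for the $X'$. A fiber of the left map is $\varprojlim(\Gamma'\cap N)\bs N(\R)$, where $N$ is the unipotent radical of a rational parabolic subgroup. The groups $\Gamma'\cap N$ are cofinal among the subgroups of finite index in $\Gamma\cap N$, by the congruence subgroup property for unipotent groups. Every class of positive degree with finite coefficients on a compact nilmanifold dies on a finite covering. So this fiber is acyclic for finite coefficients.

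Let $1$ denote the trivial inertia family. By Proposition \ref{p:desc} and \eqref{e:gaga}, we obtain cohomological equivalences
$$X^{\BS}=[\tilde X^{\BS}/\Pi]_1\to[\tilde X^{\RBS}/\Pi]_1\leftarrow[\tilde R/\Pi]_1=[\bar Y^{\an}_{[:]}/G]_{I\cap G_X}\to Y_{[:],\log}.$$
The first equality holds because $\Pi$ acts freely on $\tilde X^{\BS}$, and the second is descent along $\bar Y^{\an}_{[:]}\to\tilde R$. The chain restricts to the closed subsets lying over $C$. A finite $\Pi$-set defines compatible sheaves on all its terms. This proves (3).
\end{para}

\begin{para}
We prove Theorem \ref{t:sh}. Each connected component of $(Y,X)_{\bar\Q}$ is as in \ref{lsv}. The union of the strata of $Y$ which belong to a given conjugacy class of normalizers $P_F$ is defined over $k_0$ (\cite{P} 12.3). So, for a class $\mathcal Q$ of maximal parabolic subgroups, the union of the sets \eqref{e:face} over all components and all $Q\in\mathcal Q$ is Galois stable. Let $C_{\cP,[:]}$ be the intersection of these closed subsets over the classes $\mathcal Q$ which contain $\cP$. By \ref{strata}, it corresponds to $C_\cP^{\RBS}$. Now (1) follows from Theorem \ref{t:main}.

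The Galois group acts on the scheme $Y_{\bar\Q}$ and preserves $X_{\bar\Q}$, so it acts on the two topoi. Let $\cF$ be a torsion sheaf on one of the topoi over $k_0$. The right side of \eqref{e:pbc} does not change when $k_0$ is replaced by $\bar\Q$. So $R\pi_*\cF$ commutes with this base change, and the geometric cohomology of $\cF$ is $H^m_{\et}(Y_{\bar\Q},R\pi_*\cF)$. The Galois action on it is therefore continuous.

Apply this to $\Z/n\Z$ and $\mathcal L$ on the closed subsets $C_{\cP,[:]}$, and to their extensions by zero from the locally closed pieces. The integral cohomology of $C_\cP^{\RBS}$ is finitely generated, since each stratum is the interior of a compact manifold with corners. So the case $M=\Z_\ell$ follows by taking the limit. This proves (2).

The changes of level and the adelic translations are finite surjective $k_0$-morphisms of Baily--Borel compactifications (\cite{P} 12.3), and the topoi are functorial for them. The maps $\phi$ commute with them, by the density of the part over $X$. The other compatibilities in (3) are clear from the construction.
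\end{para}

We record two further consequences.

\begin{cor}
Let $X$ and $X'$ be as in $\ref{lsv}$ with $k=\bar\Q$, and assume that they are conjugate under an automorphism of $\bar\Q$. Then $X^{\RBS}$ and $X'^{\RBS}$ have the same profinite homotopy type, and $H^m(X^{\RBS},\Z)\cong H^m(X'^{\RBS},\Z)$ for all $m$.
\end{cor}

\begin{proof}
The Baily--Borel compactification is the $\operatorname{Proj}$ of the log canonical ring (\cite{M} Proposition 3.4). So $Y$ and $Y'$ are isomorphic as schemes, and Theorem \ref{t:main} (2) applies. A finitely generated abelian group is determined by its $\ell$-adic completions.
\end{proof}

\begin{cor}
Let $W$ be a smooth proper complex variety, and let $f:W\to Y$ be a morphism whose image meets $X$. For every ring $M$, the pullback $f^*$ factors through a ring homomorphism
$$H^*(X^{\RBS},M)\to H^*(W(\C),M).$$
\end{cor}

\begin{proof}
Enlarge $k$ so that $f$ is defined over it. Applying \ref{phix} and \ref{jump} to the generic point of $W$ gives a continuous map $W^{\an}_{[:]}\to X^{\RBS}$ over $Y(\C)$. The map $W^{\an}_{[:]}\to W(\C)$ has acyclic fibers by Theorem \ref{t:gen} (2).
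\end{proof}

For toroidal $W$, such homomorphisms were constructed in \cite{GT} and \cite{KNU2}. The corollary gives them for every resolution of $Y$.

\begin{rem}
By Theorem \ref{t:main} (1) and \cite{AZ}, the direct image of $\Q$ under $Y^{\an}_{[:]}\to Y(\C)$ is the Betti realization of the Ayoub--Zucker motive when $Y$ is a Baily--Borel compactification. We expect this to hold for every normal projective variety, but we have not proved it. Nor have we compared our Galois actions with those of \cite{AZ}, \cite{NV} and \cite{FKKN}, or treated integral models.
\end{rem}

\begin{thebibliography}{99}

\bibitem{AM}
{\sc Artin, M., Mazur, B.},
{\em Etale homotopy},
Lecture Notes in Math.\ {\bf 100}, Springer, 1969.

\bibitem{SGA4}
{\sc Artin, M., Grothendieck, A., Verdier, J.-L.},
{\em Th\'eorie des topos et cohomologie \'etale des sch\'emas (SGA 4)},
Lecture Notes in Math.\ {\bf 269}, {\bf 270}, {\bf 305}, Springer, 1972--1973.

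\bibitem{AMRT}
{\sc Ash, A., Mumford, D., Rapoport, M., Tai, Y.-S.},
{\em Smooth compactifications of locally symmetric varieties},
second edition, Cambridge Univ.\ Press, 2010.

\bibitem{AZ}
{\sc Ayoub, J., Zucker, S.},
{\em Relative Artin motives and the reductive Borel--Serre compactification of a locally symmetric variety},
Invent.\ Math.\ {\bf 188} (2012), 277--427.

\bibitem{B}
{\sc Berkovich, V.\ G.},
{\em An analog of Tate's conjecture over local and finitely generated fields},
Internat.\ Math.\ Res.\ Notices (2000), 665--680.

\bibitem{FKKN}
{\sc Fukaya, T., Kajiwara, T., Kato, K., Nakayama, C.},
{\em \'Etale cohomology groups of parabolic boundaries of Shimura varieties, I},
preprint, arXiv:2611.38787.

\bibitem{GHM}
{\sc Goresky, M., Harder, G., MacPherson, R.},
{\em Weighted cohomology},
Invent.\ Math.\ {\bf 116} (1994), 139--213.

\bibitem{GT}
{\sc Goresky, M., Tai, Y.-S.},
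{\em Toroidal and reductive Borel--Serre compactifications of locally symmetric spaces},
Amer.\ J.\ Math.\ {\bf 121} (1999), 1095--1151.

\bibitem{H}
{\sc Harris, M.},
{\em Weight zero Eisenstein cohomology of Shimura varieties via Berkovich spaces},
Pacific J.\ Math.\ {\bf 268} (2014), 275--281.

\bibitem{KNU1}
{\sc Kato, K., Nakayama, C., Usui, S.},
{\em Classifying spaces of degenerating mixed Hodge structures, IV: The fundamental diagram},
Kyoto J.\ Math.\ {\bf 58} (2018), 289--426.

\bibitem{KNU2}
{\sc Kato, K., Nakayama, C., Usui, S.},
{\em Toroidal compactifications and Borel--Serre compactifications},
Proc.\ Japan Acad.\ {\bf 101}, Ser.\ A (2025), 13--18. (Numbering as in arXiv:2107.10999.)

\bibitem{KNU3}
{\sc Kato, K., Nakayama, C., Usui, S.},
{\em Spaces of ratios of schemes and \'etale cohomology},
preprint, arXiv:2611.28464.

\bibitem{L}
{\sc Lurie, J.},
{\em Spectral algebraic geometry},
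book manuscript, 2018.

\bibitem{MS}
{\sc Morgan, J.\ W., Shalen, P.\ B.},
{\em Valuations, trees, and degenerations of hyperbolic structures, I},
Ann.\ of Math.\ {\bf 120} (1984), 401--476.

\bibitem{M}
{\sc Mumford, D.},
{\em Hirzebruch's proportionality theorem in the non-compact case},
Invent.\ Math.\ {\bf 42} (1977), 239--272.

\bibitem{NV}
{\sc Nair, A., Vaish, V.},
{\em Weightless cohomology of algebraic varieties},
J.\ Algebra {\bf 424} (2015), 147--189.

\bibitem{OO}
{\sc Odaka, Y., Oshima, Y.},
{\em Collapsing K3 surfaces, tropical geometry and moduli compactifications of Satake, Morgan--Shalen type},
MSJ Memoirs {\bf 40}, 2021.

\bibitem{P}
{\sc Pink, R.},
{\em Arithmetical compactification of mixed Shimura varieties},
Bonner Math.\ Schriften {\bf 209}, 1990.

\bibitem{R}
{\sc Raynaud, M.},
{\em Anneaux locaux hens\'eliens},
Lecture Notes in Math.\ {\bf 169}, Springer, 1970.

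\bibitem{S}
{\sc Schr\"oer, S.},
{\em Geometry on totally separably closed schemes},
Algebra Number Theory {\bf 11} (2017), 537--582.

\bibitem{T}
{\sc Thuillier, A.},
{\em G\'eom\'etrie toro\"{\i}dale et g\'eom\'etrie analytique non archim\'edienne. Application au type d'homotopie de certains sch\'emas formels},
Manuscripta Math.\ {\bf 123} (2007), 381--451.

\bibitem{Z}
{\sc Zucker, S.},
{\em Satake compactifications},
Comment.\ Math.\ Helv.\ {\bf 58} (1983), 312--343.

\end{thebibliography}
\end{document}
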